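\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Vanishing Bishop invariant]{Convergent and Divergent Normal Forms at Complex Tangents with Vanishing Bishop Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point of a real $n$-manifold in $\C^n$ is a \emph{complex tangent} if the tangent space there contains a complex line. We study real-analytic manifolds at complex tangents with Bishop invariant zero and finite Moser invariant $s$. Our main theorem gives a convergent normal form in every dimension, and finds all formal equivalences between normal forms. For surfaces, the complete invariant consists of $s-2$ arbitrary convergent series in one variable vanishing at the origin, taken modulo a cyclic group.

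We also settle the convergence problem for the two formal normal forms previously known for such surfaces. Moser's pseudo-normal form can always be reached by a biholomorphic map. The Huang--Yin normal form diverges generically, for every $s\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a germ of a real-analytic $n$-manifold in $\C^n$, $n\ge2$. The origin is a \emph{complex tangent} of $M$ if $T_0M$ contains a complex line. Bishop \cite{B} attached to each nondegenerate complex tangent a number $\gamma\in[0,\infty]$, and the point is called \emph{elliptic} if $\gamma<\frac12$. When $\gamma=0$ there are holomorphic coordinates $(z,x,w)\in\C\times\C^{n-2}\times\C$ in which $M$ is parametrized by $(z,u)\in\C\times\R^{n-2}$ as
\begin{equation}\label{M}
x=u+iE'(z,\bar z,u),\qquad w=z\bar z+E''(z,\bar z,u).
\end{equation}
Here $E'$ is real-valued, and $E',E''$ vanish to third order. The \emph{Moser invariant} $s\in\{3,4,\dots,\infty\}$ is the codimension, in the ring of complex formal functions on $M$, of the ideal generated by the holomorphic coordinates. It is unchanged by formal equivalence. For $n=2$ it is the order of $E''(0,\bar z)$.

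For $0<\gamma<\frac12$, Moser and Webster \cite{MW} found a convergent normal form by studying a reversible map, the product of two involutions of the complexification of $M$. These involutions do not exist when $\gamma=0$. Moser \cite{M} took up that case for surfaces, and proved that $M$ is biholomorphic to the quadric $w=z\bar z$ if $s=\infty$. Huang and Krantz \cite{HK}, and Huang \cite{H} for general $n$, showed that $M$ can be placed inside $\C\times\R^{n-1}$. Gong \cite{G} treated elliptic points under volume-preserving maps. See \cite{GS2} for a recent survey.

For surfaces with $s<\infty$, the following is known.

\begin{Thm}[Moser \cite{M}, Huang--Yin \cite{HY}]\label{known}
Let $n=2$ and $s<\infty$. Then $M$ is formally equivalent to a surface
\begin{equation}\label{pseudo}
M_q:\quad w=z\bar z+2\Re q(z),\qquad q(z)=z^s+\sum_{j>s}q_jz^j.
\end{equation}
One can arrange that $q_j=0$ whenever $j>s$ and $j\equiv0,1\pmod s$. The series $q$ is then unique up to $q(z)\mapsto q(\omega z)$ with $\omega^s=1$. Every formal equivalence between two real-analytic surfaces of this class converges.
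\end{Thm}

The form \eqref{pseudo} is Moser's \emph{pseudo-normal form}, and with the extra conditions it is the \emph{Huang--Yin normal form}. Both are formal, and their convergence was left open in those papers. In particular, the theorem does not say which formal invariants belong to real-analytic surfaces.

We obtain a convergent normal form in all dimensions.

\begin{Thm}\label{main}
Every manifold \eqref{M} with $s<\infty$ is biholomorphic to one of the form
\begin{equation}\label{NF}
w=z\bar z+2\Re\Big(z^s+\sum_{k=2}^{s-1}b_k(x,w)z^k\Big),\qquad (x,w)\in\R^{n-1},
\end{equation}
where the $b_k$ are convergent complex series with $b_k(0)=0$. Moreover:
\begin{enumerate}
\item The formal equivalences from the normal form with coefficients $b_k$ to the one with coefficients $\tilde b_k$ are exactly the invertible maps
$$(z,x,w)\mapsto(\omega z,X(x,w),w)$$
with $\omega^s=1$, $X$ real, and $\omega^k\tilde b_k(X,w)=b_k(x,w)$ for all $k$.
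\item For $n=2$, the biholomorphic classes with Moser invariant $s$ are in bijection with $(w\C\{w\})^{s-2}$ modulo the action $b_k\mapsto\omega^kb_k$ of the $s$-th roots of unity.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{formal}
Two manifolds \eqref{M} with $s<\infty$ that are formally equivalent are biholomorphic.
\end{Cor}

For $n=2$ the corollary is part of Theorem~\ref{known}. For $n\ge3$, where the Bishop invariant may be positive at nearby complex tangents, it is new to our knowledge.

\begin{Exa}
The rigidity in Theorem~\ref{main}(1) depends on $s$ being finite. The quadric $w=z\bar z$ in $\C^2$ is preserved by $(z,w)\mapsto(\phi(w)z,\,w\phi(w)\bar\phi(w))$ for every formal series $\phi$ with $\phi(0)\ne0$, convergent or not.
\end{Exa}

Theorem~\ref{main} and Corollary~\ref{formal} are proved in Section~\ref{classes}. The two convergence questions raised by Theorem~\ref{known} have opposite answers.

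\begin{Thm}\label{conv}
Every real-analytic surface \eqref{M} in $\C^2$ with $s<\infty$ is biholomorphic to a surface \eqref{pseudo} with $q$ convergent.
\end{Thm}

\begin{Thm}\label{div}
Fix $s\ge3$ and $r>0$. Let $\mathcal Q$ be the Banach space of complex sequences $(q_j)_{j>s}$ with $\sum|q_j|r^j<\infty$. For all $q$ outside a meagre subset of $\mathcal Q$, the Huang--Yin normal form of $M_q$ diverges.
\end{Thm}

These are proved in Sections~\ref{sconv} and~\ref{sdiv}.

Our plan resembles, and takes the notation $\fC$, $\Phi$, $H$ from, the classification of reversible maps by O'Farrell and Zaitsev \cite{OZ}. They move their problem into the group of maps $(z_1\phi(p),z_2\psi(p))$, in which functions of $p=z_1z_2$ act as scalars. They split each such map into a factor that fixes $p$ and a factor lifted from a change of $p$, and use the two factors to normalize the remaining one-variable data. We do the same with the real coordinate $w$, which equals $z\bar z$ on the quadric, in place of $p$. Their first step is the Poincar\'e--Dulac theorem. Ours is a preparation theorem in the spirit of Levinson \cite{L}. Since $w$ is a scalar and \eqref{NF} is polynomial in $z$, it amounts to a polynomial equation in a Banach algebra.

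Two ideas are borrowed. Huang and Yin \cite{HY} introduced weights adapted to $s$, and made use of the branch curve that appears in Section~\ref{sconv}. Deducing generic divergence from a linearized problem, through polynomial dependence on parameters, is the method of Ilyashenko and P\'erez-Marco \cite{PM}. Gong and Stolovitch \cite{GS1} proved divergence of normal forms for a different class of CR singularities.

\section{Notation and Preliminaries}

\subsection{Series and weights}
From now on $s<\infty$. We put $y=(x,w)$, and write $\zeta$ for an independent variable standing for $\bar z$. For a series $h(z,\zeta,y)$, let $\bar h$ be the series with conjugate coefficients, and let
$$h^*(z,\zeta,y)=\bar h(\zeta,z,y).$$
We call $h$ \emph{real} if $h^*=h$, and we set $\Re h=(h+h^*)/2$ and $\Im h=(h-h^*)/2i$.

The variables $z,\zeta$ have \emph{weight} $1$, and each component of $y$ has weight $s$. The ideal $I_N$ consists of the series whose monomials all have weight at least $N$. Put
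$$R_0=w-z^s-\zeta^s,\qquad \Delta=w+(s-1)z^s.$$

For $\varrho>0$, let $\cB_\varrho$ be the Banach algebra of series $h=\sum h_{jk\alpha}z^j\zeta^ky^\alpha$ with norm $\sum|h_{jk\alpha}|\varrho^{|\alpha|}<\infty$. Each real series splits uniquely as
\begin{equation}\label{split}
h=h_0(y)+2\Re\big(zh_1(z,y)\big)+z\zeta h_2,
\end{equation}
with $h_0,h_2$ real, and $\|h_i\|\le\|h\|$. The implicit function theorem will always be applied in real Banach spaces.

\subsection{Division}
\begin{Lem}\label{division}
Let $g(z,y)\in\cB_\varrho$.
\begin{enumerate}
\item If $\varrho<s-1$, then $g=\Delta f+\sum_{k=0}^{s-1}r_k(y)z^k$ for unique $f(z,y)$ and $r_k(y)$ in $\cB_\varrho$.
\item If $n=2$ and $\varrho>s-1$, then $g=\Delta f+r(z)$ for unique $f(z,w)$ and $r(z)$ in $\cB_\varrho$.
\end{enumerate}
Both decompositions are bounded and respect weights. Hence they also hold for formal series.
\end{Lem}

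\begin{proof}
The claims are clear if $\Delta$ is replaced by $(s-1)z^s$ in (1), or by $w$ in (2). Restoring the other term of $\Delta$ gives a fixed point equation for $f$, with contraction constant $\varrho/(s-1)$ or $(s-1)/\varrho$ respectively.
\end{proof}

\subsection{Prepared manifolds}
We call a manifold \emph{prepared} if it has the form
\begin{equation}\label{prep}
z\bar z=R(z,\bar z,y),\qquad y\in\R^{n-1},
\end{equation}
with $R$ real and convergent, and $R-R_0\in I_{s+1}$. The substance of the next lemma is the flattening theorem of \cite{HK,H}. We include a short proof.

\begin{Lem}\label{flat}
Every manifold \eqref{M} with $s<\infty$ is biholomorphic to a prepared one.
\end{Lem}

\begin{proof}
Substitute $(\lambda z,\lambda x,\lambda^2w)$ for $(z,x,w)$. The new $E',E''$ depend analytically on $\lambda$, and are $O(\lambda)$ on any fixed polydisc. In $\cB_{1/2}$ we seek a vector
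$$G=(G',G'')=y+ig(y)+zG_1(z,y),$$
with $g$ real, and a real vector $U$, such that
\begin{equation}\label{flateq}
\Im G-(E',\Im E'')(z,\zeta,\Re G')=U\rho,
\end{equation}
where $\rho=z\zeta+(\Re E'')(z,\zeta,\Re G')-\Re G''$.

At $\lambda=0$, a solution is $g=G_1=U=0$. The derivative there is
$$(g,G_1,U)\mapsto g+\Im(zG_1)-U(z\zeta-w).$$
This is an isomorphism onto the real vectors, by \eqref{split} and because $\|w\|<1$. So \eqref{flateq} has a small solution for small $\lambda>0$. Evaluation at the origin gives $G(0)=0$. Thus $(z,G)$ is a biholomorphic germ, and it maps the $n$-manifold $\{y\in\R^{n-1},\ \rho=0\}$ onto $M$.

By the invariance of $s$, the series $\rho(0,\zeta,0)$ has order $s$. Also $\rho$ is close to $z\zeta-w$. Write $\rho=z\zeta e-\rho_1$, where $\rho_1$ has no monomial divisible by $z\zeta$. Then $e$ is a real unit, and the manifold is $z\zeta=\rho_1/e$, with
$$\rho_1/e\equiv\ell(y)-\alpha z^s-\bar\alpha\zeta^s\pmod{I_{s+1}}.$$
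Here $\alpha\ne0$, and $\ell$ is a nonzero real linear form. A real linear change of $y$ makes $\ell=w$. Finally, substitute $(\nu z,x,|\nu|^2w)$ for $(z,x,w)$, where $\alpha\nu^s=|\nu|^2$.
\end{proof}

A formal equivalence from \eqref{prep} to the prepared manifold defined by $\tilde R$ is an invertible formal map $(Z,Y)$ of $(z,y)$ such that $Y-Y^*$ and $ZZ^*-\tilde R(Z,Z^*,Y)$ are multiples of $z\zeta-R$.

\begin{Lem}\label{realY}
Every nonzero multiple of $z\zeta-R$ contains a monomial divisible by $z\zeta$. Consequently, in a formal equivalence $(Z,Y)$ of prepared manifolds, $Y$ is real and depends only on $y$.
\end{Lem}

\begin{proof}
Since $s>2$, the part of lowest weight of such a multiple is divisible by $z\zeta$. The series $Y(z,y)-\bar Y(\zeta,y)$ has no such monomial, so it vanishes.
\end{proof}

\subsection{The group $\fC$ and the maps $\Phi$ and $H$}\label{group}
Let $\fC$ be the group of formal maps
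$$(z,y)\mapsto(\phi(y)z,Y(y)),$$
where $\phi(0)\ne0$ and $Y$ is real and invertible. It is our counterpart of the centralizer used in \cite{OZ}. Each element factors uniquely as $H(Y)\Phi(\phi)$, where
$$\Phi(\phi)(z,y)=(\phi(y)z,y),\qquad H(Y)(z,y)=(z,Y(y)).$$

Consider equations
\begin{equation}\label{pre}
z\zeta=c(y)-2\Re\sum_{k=2}^sb_k(y)z^k,
\end{equation}
with $c$ real, $c(0)=0$, and $b_k(0)=0$ for $k<s$. The group acts on them as follows:
\begin{equation}\label{action}
\begin{aligned}
\Phi(\phi)&:(c,b_k)\mapsto(\phi\phi^*c,\ \phi^{1-k}\phi^*b_k),\\
H(Y)&:(c,b_k)\mapsto(c\circ Y^{-1},\ b_k\circ Y^{-1}).
\end{aligned}
\end{equation}
A prepared manifold of the shape \eqref{pre} will be called \emph{prenormal}. For such a manifold $c=w+O(|y|^2)$ and $b_s(0)=1$. By Lemma~\ref{realY}, it determines $c$ and the $b_k$.

\section{The Transformation Equation}

\subsection{Scaling}
Substituting $(\lambda z,\lambda^sy)$ for $(z,y)$ turns \eqref{prep} into
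\begin{equation}\label{scaled}
z\zeta=\eps R_\lambda,\qquad \eps=\lambda^{s-2},\quad R_\lambda=\lambda^{-s}R(\lambda z,\lambda\zeta,\lambda^sy).
\end{equation}
For each $\varrho$, the map $\lambda\mapsto R_\lambda\in\cB_\varrho$ is analytic near $0$, with value $R_0$ at $0$. So we may regard $M$ as a perturbation of the reducible equation $z\zeta=0$.

\subsection{The equation and its linear part}
Take series $F(z,y)$, $a(y)$, $B(z,y)$, and real series $c(y)$, $U(z,\zeta,y)$. Put $Z=\eps a+zF$, and
\begin{equation}\label{Xi}
\begin{split}
\Xi={}&RFF^*+2\Re(a^*zF)+\eps aa^*-c\\
&+2\Re B(Z,y)-U(z\zeta-\eps R).
\end{split}
\end{equation}
Expanding $ZZ^*$ gives the identity
\begin{equation}\label{identity}
\eps\Xi=ZZ^*-\eps\big(c-2\Re B(Z,y)\big)-(FF^*+\eps U)(z\zeta-\eps R).
\end{equation}
Suppose that $\eps\ne0$, $F(0)=1$ and $a(0)=U(0)=0$. If $\Xi=0$, then $(Z,y)$ maps $z\zeta=\eps R$ onto $z\zeta=\eps(c-2\Re B)$.

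For $\eps=0$ and $R=R_0$, the equation $\Xi=0$ has the \emph{base solution} $F=1$, $a=0$, $c=w$, $B=z^s$, $U=0$. Write
$$F=1+F_0(y)+zF_1(z,y),\qquad c=w+c_1,\qquad B=z^s+B_1.$$
The derivative of $\Xi$ at the base solution, in the unknowns $F_0$, $F_1$, $a$, $c_1$, $B_1$, $U$, is
\begin{equation}\label{L}
\begin{split}
L={}&2w\Re F_0-c_1-z\zeta\big[U+2\Re(\zeta^{s-1}F_1)\big]\\
&+2\Re\big[z^s\big((s-1)F_0-F_0^*\big)+z(\Delta F_1+a^*)+B_1\big].
\end{split}
\end{equation}

\subsection{Formal solutions}
The \emph{level} of a homogeneous component of an unknown is the weight of its contribution to $L$. It equals its own weight plus $s$, $s+1$, $1$, $0$, $0$, $2$ for $F_0$, $F_1$, $a$, $c_1$, $B_1$, $U$ respectively. The level of a component of $R-R_0$ is its weight. We require all levels to exceed $s$.

Expand $\Xi$ in these components. Inspection of \eqref{Xi} shows that a term containing $\eps^i$ and components of levels $N_1,\dots,N_m$ has weight
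\begin{equation}\label{weight}
s+(s-2)i+\sum_{l=1}^m(N_l-s).
\end{equation}
The terms with $m=0$ cancel, so $\Xi\in I_{s+1}$.

\begin{Lem}\label{formalsol}
Let the unknowns range over a real vector space, graded by level, that $L$ maps bijectively onto the real elements of $I_{s+1}$. Then $\Xi=0$ has exactly one formal solution in that space.

Its coefficients of level $N$ are polynomials in $\eps$ and the real and imaginary parts of the coefficients of $R-R_0$. They are homogeneous of degree $N-s$, if $\eps$ has degree $s-2$ and a coefficient of weight $j$ has degree $j-s$.
\end{Lem}

\begin{proof}
By \eqref{weight}, the part of weight $N$ of $\Xi$ is $L$ applied to the unknowns of level $N$, plus a polynomial in $\eps$, the components of $R-R_0$, and the unknowns of lower level. Solve by induction on $N$. The homogeneity also follows from \eqref{weight}.
\end{proof}

\section{Reduction to $\fC$}

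In this section we impose
\begin{equation}\label{gauge}
F_0=0,\qquad B_1=\sum_{k=2}^s\beta_k(y)z^k,\quad \beta_k(0)=0.
\end{equation}

\begin{Lem}\label{iso}
Under \eqref{gauge}, $L$ is a bijection onto the real elements of $I_{s+1}$, both formally and in $\cB_1$.
\end{Lem}

\begin{proof}
Split a real $h\in I_{s+1}$ as in \eqref{split}. By \eqref{L}, the equation $L=h$ says that
\begin{gather*}
c_1=-h_0,\qquad \Delta F_1+a^*+\sum_{k=2}^s\beta_kz^{k-1}=h_1,\\
U=-h_2-2\Re(\zeta^{s-1}F_1).
\end{gather*}
The second equation is uniquely solvable by Lemma~\ref{division}(1), since $1<s-1$. As $h_1\in I_s$, the series $a$ and $\beta_k$ vanish at $0$.
\end{proof}

\begin{Pro}\label{exist}
Every prepared manifold is biholomorphic to a prenormal one.
\end{Pro}

\begin{proof}
Take $R=R_\lambda$ and $\eps=\lambda^{s-2}$ in \eqref{Xi}, with the unknowns in $\cB_1$ subject to \eqref{gauge}. Then $\Xi$ is a polynomial in the unknowns, analytic in $\lambda$, with values in the real elements of $I_{s+1}\cap\cB_1$. By Lemma~\ref{iso} and the implicit function theorem, $\Xi=0$ has a solution for small $\lambda>0$. Apply \eqref{identity}, and undo the scaling.
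\end{proof}

\begin{Pro}\label{inC}
Every formal equivalence between prenormal manifolds belongs to $\fC$.
\end{Pro}

\begin{proof}
Let the source be $z\zeta=R$, and let the target have data $\tilde c,\tilde b_k$. By Lemma~\ref{realY}, the second component of the equivalence is a real map $Y(y)$. Since the equivalence is invertible, its first component can be written as $\phi(y)Z$, where $\phi(0)\ne0$ and
$$Z=a(y)+zF,\qquad F=1+zF_1,\quad a(0)=0.$$

Pull back the equation of the target and divide by $\phi\phi^*$. We find that $ZZ^*-c+2\Re B(Z,y)$ is a multiple of $z\zeta-R$, where
$$c=\frac{\tilde c(Y)}{\phi\phi^*},\qquad B=\sum_{k=2}^sb_kz^k,\quad b_k=\frac{\phi^{k-1}\,\tilde b_k(Y)}{\phi^*}.$$
By \eqref{identity}, $\Xi=0$ holds with $\eps=1$ for some real $U$.

All terms of $\Xi$ other than the last lie in $I_s$, so $U\in I_{s-2}$. The part of weight $s$ of $\Xi=0$ then gives $c=w+O(|y|^2)$, $b_s(0)=1$ and $U\in I_{s-1}$. Hence all levels exceed $s$, and \eqref{gauge} holds.

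The source is prenormal, so its own data give a solution with $F_1=a=U=0$. By Lemmas~\ref{formalsol} and~\ref{iso}, the two solutions agree. Thus $Z=z$.
\end{proof}

\section{Equivalence Classes}\label{classes}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{flat} and Proposition~\ref{exist}, we may assume that $M$ is prenormal. Write $b_s=e^\beta$ with $\beta(0)=0$, and put
$$\phi=\exp\Big(\frac{\Re\beta}{s-2}+\frac{i\Im\beta}{s}\Big).$$
Then $\phi^{s-1}=\phi^*b_s$. By \eqref{action}, $\Phi(\phi)$ makes $b_s=1$. Next, $H(Y)$ with $Y=(x,\phi\phi^*c)$ makes $c=w$ and keeps $b_s=1$. Both maps converge, and the result is \eqref{NF}.

By Proposition~\ref{inC}, an equivalence between two normal forms is some $H(Y)\Phi(\phi)$. It preserves $b_s=1$, so $\phi^s=\phi\phi^*$. At the origin this says that $\omega=\phi(0)$ is an $s$-th root of unity. Writing $\phi=\omega e^g$ with $g(0)=0$, we get $sg=g+g^*$. So $g$ is real and $(s-2)g=0$, which gives $\phi=\omega$. Statement (1) now follows from \eqref{action}.

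Each choice of convergent $b_k$ vanishing at $0$ defines a manifold \eqref{M} with Moser invariant $s$. When $n=2$ there is no variable $x$, so (2) follows from (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{formal}]
Put both manifolds in normal form. By Theorem~\ref{main}(1), for some $\omega$ the real-analytic system $\omega^k\tilde b_k(X,w)=b_k(x,w)$ has a real formal solution $X$ with $(X,w)$ invertible. By Artin's theorem \cite{A}, a formal solution of an analytic system agrees to any given order with a convergent solution. Choose a real convergent solution with the same $1$-jet as $X$. It defines a biholomorphic equivalence.
\end{proof}

\section{Convergence of Moser's Form}\label{sconv}

Let $n=2$, and let $M$ be given by \eqref{scaled}. We want to solve $\Xi=0$ with $B=q(z)$. Now $B$ is no longer a polynomial, and forming $q(Z)$ requires $q$ on a larger disc than the one on which $\Xi$ is controlled. We gain the extra room by reading $q$ off a curve in the complexified surface. Throughout this section $\varrho=s5^s$.

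\subsection{The ramification curve}
For $\lambda\ne0$, let $\Sigma$ be the curve on which $z\zeta-\eps R_\lambda$ and its $z$-derivative both vanish. The point $(z,\zeta,w)=(t,\eps\xi(t),\mu(t))$ lies on $\Sigma$ if
$$\xi=\partial_zR_\lambda(t,\eps\xi,\mu),\qquad t\xi=R_\lambda(t,\eps\xi,\mu).$$
Put $\xi=t^{s-1}\xi_1$ and $\mu=t^s\mu_1$. Since $R_\lambda\in I_s$, we may divide these equations by $t^{s-1}$ and $t^s$. At $\lambda=0$ they become $\xi_1=-s$ and $\xi_1=\mu_1-1$.

The implicit function theorem gives a solution for small $\lambda$, analytic in $\lambda$, among bounded holomorphic functions on $|t|<5$. At $t=0$ the divided equations do not involve $\lambda$, so
\begin{equation}\label{orders}
\xi=-st^{s-1}+O(t^s),\qquad \mu=(1-s)t^s+O(t^{s+1}).
\end{equation}
For small $\lambda$ we have $\sup|\eps\xi|<\frac12$ and $\sup|\mu|<\varrho$.

\subsection{The operator $K$}
Let $F=1+zF_1$ and $c=w+c_1$, with $F_1$ and $c_1$ small in $\cB_\varrho$, and $c_1=O(w^2)$. Let $q=z^s+\sum_{j>s}q_jz^j$, with small norm $\sum|q_j|2^j$. Define functions of $t$ by
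$$\eta=\xi\,\bar F(\eps\xi,\mu),\qquad v=c(\mu),\qquad \theta=\frac{v'}{\eta'}-\eps\,\bar q'(\eps\eta).$$
On $|t|<5$, the functions $\eta/t^{s-1}$ and $v/t^s$ are close to $-s$ and $1-s$. Hence $\theta$ is close to the identity on $|t|<4$, and $\theta=t+O(t^2)$ by \eqref{orders}. So $\theta^{-1}$ is defined on the disc of radius $3$, and we may put
$$K(z)=-\int_0^z\eta\big(\theta^{-1}(\tau)\big)\,d\tau=z^s+O(z^{s+1}).$$

The function $K$ is bounded on that disc, so it lies in the same affine space as $q$. Every substitution, differentiation and inversion above is followed by restriction to a smaller disc, or has its values well inside the domain. Therefore $K$ depends analytically on $(\lambda,F_1,c_1,q)$. At $\lambda=0$ it depends only on $c_1$, and it equals $z^s$ if also $c_1=0$.

\begin{proof}[Proof of Theorem~\ref{conv}]
Take $a=F_0=0$, $B=q$, $R=R_\lambda$ and $\eps=\lambda^{s-2}$ in \eqref{Xi}. Introduce a further unknown $\psi(z)=O(z^{s+1})$ in $\cB_\varrho$, and consider the system
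\begin{equation}\label{system}
\Xi+2\Re\psi(z)=0,\qquad q=K.
\end{equation}
Since $\|zF\|<2$, it is analytic in $(\lambda,F_1,c_1,U,\psi,q)$. It holds at the base solution, with $\lambda=0$ and $\psi=0$.

The linearized system there is triangular. By \eqref{split} and \eqref{L}, the part depending only on $w$ determines $c_1$. The second equation then determines the variation of $q$. Lemma~\ref{division}(2) determines $F_1$ and $\psi$, and the part divisible by $z\zeta$ determines $U$. So \eqref{system} has a solution for some small $\lambda>0$.

We claim that $\psi=0$. Put $Z=zF$, and
$$\Gamma=\eps^{-1}ZZ^*-c(w)+q(Z)+\bar q(Z^*)+\psi(z)+\bar\psi(\zeta).$$
By \eqref{identity}, $\Gamma$ is a unit times $z\zeta-\eps R_\lambda$. Hence $\Gamma$ and $\partial_z\Gamma$ vanish on $\Sigma$. Along $\Sigma$ near the origin we have $Z^*=\eps\eta$, $Z_z=1+O(t)$ and $Z_w=O(t^2)$. The equation $\partial_z\Gamma=0$ reads
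\begin{equation}\label{first}
\eta+q'(Z)=-\psi'(t)/Z_z.
\end{equation}
Differentiate $\Gamma=0$ with respect to $t$. Using \eqref{first} and $dZ/dt=Z_z+Z_w\mu'$, we obtain
\begin{equation}\label{second}
(Z-\theta)\,\eta'=\frac{\psi'(t)Z_w\mu'}{Z_z}-\frac d{dt}\bar\psi(\eps\xi).
\end{equation}

Suppose that $\psi$ has finite order $N$, so that $N>s$. The two terms on the right of \eqref{second} have orders at least $N+s$ and $N(s-1)-1$, while $\eta'$ has order $s-2$. Since $(N-1)(s-1)\ge N$, it follows that $Z-\theta=O(t^N)$. But $q=K$ gives $q'(\theta)=-\eta$. So the left side of \eqref{first} is $O(t^N)$, whereas its right side has order exactly $N-1$. This contradiction proves the claim.

Thus $(Z,c(w))$ maps $M$ onto $z\zeta=\eps(w-2\Re q(z))$. Undoing the scaling gives \eqref{pseudo}.
\end{proof}

\section{Divergence of the Huang--Yin Form}\label{sdiv}

Let $n=2$, and put $J=\{j>s: j\not\equiv0,1\pmod s\}$.

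\subsection{The coefficients as polynomials}
Take $R=w-2\Re q(z)$ in \eqref{Xi}, and regard $\eps$ as an independent parameter. We now leave $F_0$ free, and require
$$B=h(z)=z^s+\sum_{N\in J}h_Nz^N.$$

On this space of unknowns, $L$ is again a formal bijection onto the real elements of $I_{s+1}$. Indeed, by Lemma~\ref{division}(2), a series divisible by $z$ is determined modulo $z\Delta$ by its restriction to $w=(1-s)z^s$. Apply this to the last bracket in \eqref{L}. The exponents congruent to $0$ modulo $s$ determine $(s-1)F_0-F_0^*$, and hence $F_0$. Those congruent to $1$ determine $a$, and the others determine $B_1$. Then $F_1$, $c_1$ and $U$ are found in turn.

Lemma~\ref{formalsol} therefore gives polynomials $h_N(\eps,q)$ in $\eps$, $\Re q_j$ and $\Im q_j$. They are homogeneous of degree $N-s$, where $\eps$ has degree $s-2$ and $q_j$ has degree $j-s$. By \eqref{identity} and Theorem~\ref{known}, the numbers $h_N(1,q)$ are the coefficients of the Huang--Yin normal form of $M_q$, up to a rotation.

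We single out the series
$$q^0=z^s+\tfrac{s-1}{s+1}z^{s+2},$$
which is already in Huang--Yin form. Let $D_{Nj}$ be the derivative of $h_N(0,q)$ with respect to $\Re q_j$ at $q=q^0$.

\begin{Lem}\label{baire}
If Theorem~\ref{div} fails, there is a constant $C$ such that $|D_{Nj}|\le C^N$ for all $N\in J$ and $s<j\le N$.
\end{Lem}

\begin{proof}
We use a standard consequence of Chebyshev's inequality. If a polynomial of degree at most $N$, $N\ge1$, is bounded by $1$ on a given interval, then its coefficients are bounded by $C^N$, with $C$ depending only on the interval.

The set of $q$ with convergent normal form is the union of the closed sets
$$\{q\in\mathcal Q:|h_N(1,q)|\le m^N\text{ for all }N\in J\},\qquad m=1,2,\dots.$$
If it is not meagre, one of these sets contains a ball. Each $h_N$ has ordinary degree at most $N$. Restricting it to real lines through the centre of the ball, we get a bound $|h_N(1,q)|\le C_1^N$ on any given bounded subset of $\mathcal Q$.

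For $0\le\lambda\le1$ put $q^{(\lambda)}_j=\lambda^{j-s}q_j$. This does not increase the norm. By homogeneity, $h_N(1,q^{(\lambda)})$ is a polynomial in $\lambda$ of degree at most $N-s$, and the coefficient of $\lambda^{N-s}$ is $h_N(0,q)$. Hence $|h_N(0,q)|\le C_2^N$ on any given bounded set. Apply this to $q=q^0+\tau r^{-j}z^j$ for $-1\le\tau\le1$, and take the coefficient of $\tau$.
\end{proof}

\subsection{The linearized problem}
If $q$ has real coefficients, then so does the solution of $\Xi=0$, by uniqueness. Setting $\eps=\zeta=0$, we find
$$(w-q(z))F(z,w)F(0,w)+a(w)zF(z,w)-c(w)+h\big(zF(z,w)\big)=0.$$
At $q=q^0$ the solution is $F=1$, $a=0$, $c=w$, $h=q^0$. Put
$$m(z)=q^0-z(q^0)'=(1-s)z^s(1+z^2).$$
Differentiating in a real direction $\dot q$ gives
$$\dot q=(w-m)\dot F+(w-q^0)\dot F_0+z\dot a-\dot c+\dot h.$$
At $z=0$ this says that $\dot c=2w\dot F_0$. Substituting $w=m(z)$, we arrive at
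\begin{equation}\label{lin}
\dot q=\dot h+z\,\dot a(m)-(m+q^0)\,\dot F_0(m).
\end{equation}

We have $m+q^0=(2-s)z^s(1+\kappa z^2)$ for a constant $\kappa$. For $j>s$ define
$$e_j=\begin{cases}
z^j,& j\in J,\\
z^j(1+z^2)^k,& j=ks+1,\\
z^j(1+z^2)^k(1+\kappa z^2),& j=(k+1)s.
\end{cases}$$
Write $e_j=\sum_NT_{Nj}z^N$. The matrix $T$ is lower triangular, with ones on the diagonal. The last two terms of \eqref{lin} are formal combinations of the $e_j$ with $j\notin J$. Therefore
\begin{equation}\label{DT}
D_{Nj}=(T^{-1})_{Nj}\qquad(N\in J).
\end{equation}

\subsection{The symbol}
The entry $T_{Nj}$ vanishes unless $N=j+2d$ with $d\ge0$. On each residue class of $j$ modulo $s$, the entry $T_{j+2d,j}$ is a polynomial in $j$ of degree at most $d$. For $d\ge1$, its coefficient of $j^d$ is $1/(s^dd!)$ if $j\equiv0,1$, and is zero otherwise.

Let $S$ be the operator on $\C^{\Z/s\Z}$ that sends the basis vector with index $\rho$ to the one with index $\rho+2$. Let $\Pi$ be the coordinate projection onto the indices $0,1$. The coefficients just found are collected in the matrix function
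$$\sigma(\tau)=I+\sum_{d\ge1}\frac{\tau^dS^d\Pi}{s^dd!}=I-\Pi+e^{\tau S/s}\,\Pi.$$
Write $\sigma(\tau)^{-1}=\sum_d\gamma_d\tau^d$ near $\tau=0$.

For $d\ge1$ we have $\sum_{l=0}^dT_{j+2d,j+2l}(T^{-1})_{j+2l,j}=0$. By induction on $d$, it follows that $(T^{-1})_{j+2d,j}$ is a polynomial in $j$ of degree at most $d$ on each class $j\equiv\rho$, $j>s$. Comparing top coefficients shows that its coefficient of $j^d$ is the entry $(\gamma_d)_{\rho+2d,\rho}$.

\begin{Lem}\label{pole}
The function $(I-\Pi)\sigma(\tau)^{-1}\Pi$ is not entire.
\end{Lem}

\begin{proof}
Let $A_1=\Pi e^{\tau S/s}\Pi$ and $A_2=(I-\Pi)e^{\tau S/s}\Pi$, regarded as maps on the range of $\Pi$. The function in question is $-A_2A_1^{-1}$.

Put $\omega=e^{2\pi i/s}$. Diagonalizing $S$ and using the Cauchy--Binet formula, we get
$$\det A_1(\tau)=\frac1{s^2}\sum_{0\le k<l<s}|\omega^k-\omega^l|^2\exp\Big(\frac{\tau(\omega^{2k}+\omega^{2l})}s\Big).$$
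All coefficients are positive. The exponents for $(k,l)=(0,1),(0,2),(1,2)$ are not all equal, because $\omega^2\ne1$. So $\det A_1$ is an entire function of exponential type that is not a single exponential. By Hadamard's factorization theorem, it has a zero $\tau_0$.

Choose $v\ne0$ in the range of $\Pi$ with $A_1(\tau_0)v=0$. If $A_2A_1^{-1}$ were entire, we would also have $A_2(\tau_0)v=0$. This is impossible, since $e^{\tau_0S/s}$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{div}]
By Lemma~\ref{pole}, there are $\delta>0$, $\rho\in\{0,1\}$, and infinitely many $d$ such that
$$\rho+2d\not\equiv0,1\pmod s,\qquad |(\gamma_d)_{\rho+2d,\rho}|\ge\delta^d.$$
For such a $d$, put $j_i=\rho+(i+2)s$ for $0\le i\le d$. Then $j_i+2d\in J$. Taking the $d$-th difference of the polynomial $(T^{-1})_{j+2d,j}$ and using \eqref{DT}, we find
$$\sum_{i=0}^d(-1)^{d-i}\binom di D_{j_i+2d,\,j_i}=s^d\,d!\,(\gamma_d)_{\rho+2d,\rho}.$$
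Hence $|D_{Nj}|\ge d!\,(s\delta/2)^d$ for some $j\le N\le(s+2)d+2s+1$. For large $d$ this exceeds $C^N$, whatever the constant $C$. The theorem follows from Lemma~\ref{baire}.
\end{proof}

\begin{Rem}
The proof of Theorem~\ref{div} does not produce a surface with polynomial $q$ and divergent Huang--Yin form, and we do not know one. Nor do we know whether Corollary~\ref{formal} holds when $n\ge3$ and $s=\infty$.
\end{Rem}

\begin{thebibliography}{GS2}

\bibitem[A]{A} M. Artin, On the solutions of analytic equations, \emph{Invent. Math.} \textbf{5} (1968), 277--291.

\bibitem[B]{B} E. Bishop, Differentiable manifolds in complex Euclidean space, \emph{Duke Math. J.} \textbf{32} (1965), 1--21.

\bibitem[G]{G} X. Gong, Normal forms of real surfaces under unimodular transformations near elliptic complex tangents, \emph{Duke Math. J.} \textbf{74} (1994), 145--157.

\bibitem[GS1]{GS1} X. Gong and L. Stolovitch, Real submanifolds of maximum complex tangent space at a CR singular point, II, \emph{J. Differential Geom.} \textbf{112} (2019), 121--198.

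\bibitem[GS2]{GS2} X. Gong and L. Stolovitch, A survey on normal forms of real submanifolds with CR singularity, arXiv:2605.13157.

\bibitem[H]{H} X. Huang, On an $n$-manifold in $\C^n$ near an elliptic complex tangent, \emph{J. Amer. Math. Soc.} \textbf{11} (1998), 669--692.

\bibitem[HK]{HK} X. Huang and S. G. Krantz, On a problem of Moser, \emph{Duke Math. J.} \textbf{78} (1995), 213--228.

\bibitem[HY]{HY} X. Huang and W. Yin, A Bishop surface with a vanishing Bishop invariant, \emph{Invent. Math.} \textbf{176} (2009), 461--520.

\bibitem[L]{L} N. Levinson, Transformation of an analytic function of several variables to a canonical form, \emph{Duke Math. J.} \textbf{28} (1961), 345--353.

\bibitem[M]{M} J. Moser, Analytic surfaces in $\C^2$ and their local hull of holomorphy, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} \textbf{10} (1985), 397--410.

\bibitem[MW]{MW} J. Moser and S. M. Webster, Normal forms for real surfaces in $\C^2$ near complex tangents and hyperbolic surface transformations, \emph{Acta Math.} \textbf{150} (1983), 255--296.

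\bibitem[OZ]{OZ} A. G. O'Farrell and D. Zaitsev, Formally-reversible maps of $\C^2$, arXiv preprint, 2011.

\bibitem[PM]{PM} R. P\'erez-Marco, Convergence or generic divergence of the Birkhoff normal form, \emph{Ann. of Math.} \textbf{157} (2003), 557--574.

\end{thebibliography}

\end{document}
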